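# Fair and Efficient Allocation of Indivisible Chores Is PPAD-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every instance of indivisible chores with additive costs has an allocation that is envy-free up to one chore (EF1) and Pareto optimal (PO). Whether one can be found in polynomial time has been open. We prove that finding one is PPAD-hard. This holds even if the costs are polynomially bounded and nearly identical, and even if EF1 is relaxed to EF$k$ for any fixed $k$. So, unlike for goods, there is no pseudo-polynomial algorithm unless PPAD = FP. We also prove that finding an EF1 and fractionally Pareto optimal allocation is in PPAD. The reduction builds on the difference-of-convex description of divisible chores markets in logarithmic prices, due to Chen, Jiang and So.

## 1. Introduction

There are $n$ agents and $m$ indivisible chores. Agent $i$ has rational cost $c_{ij}\ge0$ for chore $j$, and $c_i(S)=\sum_{j\in S}c_{ij}$. An allocation $X=(X_1,\dots,X_n)$ is a partition of the chores. It is

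- **EF$k$** if for all $i,i'$ there is $S\subseteq X_i$ with $|S|\le k$ and $c_i(X_i\setminus S)\le c_i(X_{i'})$;
- **weakly PO** if no allocation strictly lowers every agent's cost;
- **PO** if no allocation lowers some agent's cost without raising another's;
- **fPO** if no fractional allocation does so.

Thus fPO implies PO, which implies weak PO.

### Previous results

For goods, EF1 and PO allocations exist (Caragiannis et al. [3]) and can be found in pseudo-polynomial time (Barman, Krishnamurthy and Vaish [1]).

For chores, Mahara [14] proved that EF1 and fPO allocations exist. Polynomial algorithms for EF1 and PO are known in special cases, including constant $n$ [14], bivalued costs [7, 10], and $m\le n+O(1)$ [19]. Murhekar [15] and Teh [19] list the general problem as open in November and December 2026.

To our knowledge, no hardness result was known for this search problem, with either PO or fPO. The closest results concern other problems.

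- With prescribed bundle sizes, deciding whether an EF1 and PO allocation exists is NP-hard [19].
- Finding a *contiguous* EF$k$ allocation on a path is PPAD-complete [11].
- For *divisible* chores, finding an exact competitive equilibrium is CLS-complete [12, 13], while approximate equilibrium has an FPTAS [2, 4, 5].

### New results

**Theorem 1.** Fix an integer $k\ge1$ and a constant $\eta>0$. Finding an EF$k$ and weakly PO allocation of chores is PPAD-hard. This holds even if all costs lie in $\{1,\dots,n^7\}$ and $c_{ij}\le(1+\eta)c_{i'j}$ for all $i,i',j$.

**Theorem 2.** Finding an EF1 and fPO allocation of chores is in PPAD.

**Corollary 3.** For every fixed $k\ge1$, finding an EF$k$ and fPO allocation is PPAD-complete, and finding an EF$k$ and PO allocation is polynomial-time equivalent to it. Unless PPAD = FP, neither problem has a pseudo-polynomial algorithm.

We state the PO case as an equivalence because PO is not known to be efficiently verifiable. Theorem 1 also rules out an FPTAS that relaxes both fairness and efficiency by a factor $1+\varepsilon$. For $\varepsilon<1/(mn^7)$, integrality turns the relaxed conditions into EF$k$ and weak PO.

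### The approach

Chen, Jiang and So [5], building on [4], showed that the equilibria of a divisible chores market with earning requirements $B_i$ are the stationary points of

$$\sum_i B_i\max_j(\mu_j-\log c_{ij})\;-\;\Big(\sum_iB_i\Big)\log\sum_j e^{\mu_j},$$

where $\mu$ is the vector of log-prices. This is a difference of convex functions, and its subgradients measure excess demand. They used this structure to design algorithms. We use it to design instances.

**Making the two parts cancel.** Many agents with evenly spaced cost ratios make the first term nearly quadratic, with a graph Laplacian as its Hessian. Once prices are normalized, the second term contributes a negative diagonal matrix. On the hyperplane of vectors with sum zero, a Laplacian minus a diagonal matrix can be any quadratic form; see identity (2). For goods the diagonal term has the opposite sign, and this cancellation is unavailable.

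**Making one-way gates.** A potential alone gives only symmetric interactions, and its approximate stationary points are easy to find. We break the symmetry with indivisibility. When one price exceeds another, a team of agents must take some large chores, and some members then carry more than their share. This excess perturbs the stationarity equations. We choose the quadratic form so that the excess sets the output of a gate and barely affects its inputs.

**Handling PO rather than fPO.** Without supporting prices, an overloaded agent might shed small chores instead. To exclude this, the large chores form a packing puzzle that encodes *the same* PPAD instance. A perfect packing exists, so shedding is Pareto dominated. Hence the allocation either displays a perfect packing or operates the gates correctly. Either outcome solves the instance.

Several ingredients have precedents. The CLS-hardness proofs [12, 13] encode objectives in Taylor expansions of price potentials. Tröbst and Vazirani [20] use interpolating agents to extract prices from envy-free efficient lotteries. Adding a strong all-to-all interaction to realize arbitrary dynamics goes back to Smale [18].

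## 2. Two encodings of a PPAD-complete problem

An instance of **Pure-Circuit** consists of nodes and gates, with each node the output of exactly one gate. A solution gives each node a value in $\{0,1,\bot\}$, subject to the following rules.

- **NOR** has two inputs and one output. If both inputs are 0, the output is 1. If some input is 1, the output is 0.
- **PURIFY** has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, both outputs equal it.

A solution always exists, and finding one is PPAD-complete [6]. Fix an instance $\mathcal I$. We encode it in two ways.

A *network*, a variant of the threshold games of [17], is a set $G$ of $N$ nodes. Each node $g$ has an input set $I(g)\subseteq G$ with $|I(g)|\le2$ and a threshold $t_g\in\{3,6\}$. A vector $z\in\mathbb Q^G$ *solves* the network if, for every $g$,

$$z_g\ge-1,\qquad \sum_{h\in I(g)}z_h\ge t_g+1\Rightarrow z_g\le1,\qquad \sum_{h\in I(g)}z_h\le t_g-1\Rightarrow z_g\ge8. \tag{1}$$

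**Lemma 4.** One can construct in polynomial time a network such that every solution yields, in polynomial time, a solution of $\mathcal I$.

*Proof.* Read $z_g\le1$ as 0, $z_g\ge8$ as 1, and anything else as $\bot$. A node with threshold 3 computes NOR of its inputs. A node with one input and either threshold negates a Boolean input.

For PURIFY with input $u$, add two nodes with input set $\{u\}$ and thresholds 3 and 6. Let the two outputs be their negations. The number $z_u$ lies outside at least one of the intervals $(2,4)$ and $(5,7)$, so at least one output is Boolean. A Boolean input is copied to both outputs. ∎

A *puzzle* has $q$ bins, a capacity $B$, and pieces of sizes in $\{1,B\}$ with total size $qB$. Each piece has a nonempty set of allowed bins. A *perfect packing* puts every piece in an allowed bin so that every bin has load $B$.

**Lemma 5.** One can construct in polynomial time a puzzle that has a perfect packing, such that every perfect packing yields, in polynomial time, a solution of $\mathcal I$.

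*Proof.* We use a standard scheduling gadget (cf. [8]). Encode each node value by two bits and write the gate rules as a CNF formula, with $p$ variables and $B$ clauses. The formula is satisfiable because $\mathcal I$ has a solution.

Create one bin per literal, so $q=2p$. Create these pieces:

- for each variable, a piece of size $B$, allowed in the bins of its two literals;
- for each clause, a unit piece, allowed in the bins of its literals;
- $(p-1)B$ unit pieces, allowed everywhere.

Given a satisfying assignment, put each variable piece on the false literal and each clause piece on a true literal, then fill the bins with the remaining pieces. Conversely, in a perfect packing a bin with a variable piece holds nothing else. Declaring those literals false satisfies every clause. ∎

## 3. The construction

### A quadratic function

There is a set of *types* $V=\{0\}\cup\{g,g':g\in G\}$, of size $r=2N+1$. Put

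$$T=20kB,\quad \beta=\frac1{2Tq},\quad \kappa=\frac{\beta}{20N},\quad K=\kappa^{-2},\quad E=1000r,\quad J=\frac{E}{2k\beta}.$$

Then $1/\kappa$ and $J/2$ are integers, and $k\beta\le1/40$. For $\pi\in\mathbb R^V$ define

$$R_g(\pi)=\pi_g-\pi_{g'}-\kappa\Big(t_g+\sum_{h\in I(g)}\pi_h\Big),\qquad Q(\pi)=\frac12\sum_{g\in G}\big(\pi_g^2+KR_g(\pi)^2\big).$$

Write $E\nabla Q(\pi)=H\pi+b$. The symmetric matrix $H$ and the vector $b$ are integral, because $R_g/\kappa$ has integer coefficients. Note that $Q$ does not depend on $\pi_0$. Put

$$\Lambda=r\max_{u,v}|H_{uv}|+\max_v|b_v|+kJ+14r,\qquad M=30r^2\Lambda,\qquad C=(M+3)\Lambda,$$

$$L_{uv}=C-H_{uv}\quad(u\ne v),\qquad D_v=Cr-\sum_uH_{uv}.$$

We have $L_{uv}\ge C/2$ and $1\le D_v\le2Cr$. Also $C\ge H_{g'g'}=EK$, so $5/C\le\kappa/4$. Comparing coefficients gives the cancellation identity

$$\sum_{u\ne v}L_{uv}(\pi_v-\pi_u)-D_v\pi_v=(H\pi)_v-C\sum_u\pi_u. \tag{2}$$

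### The small parameter

All parameters so far, and the reciprocals of $\beta$ and $\kappa$, are polynomially bounded in $|\mathcal I|$. The last parameter is $\rho>0$, where $1/\rho$ is a multiple of $4B/\kappa$.

We write $O^*(y)$ for a quantity of absolute value at most $P(|\mathcal I|)\,y$, where the polynomial $P$ is **independent of $\rho$ and of the allocation**. Only finitely many such polynomials occur. We take $1/\rho$ polynomially bounded, but large enough that each $O^*(\rho)$ term is smaller than the $\rho$-independent quantities it is compared with, such as $\kappa/4$ or $1/L_{uv}$. We write $x=y\pm c$ for $|x-y|\le c$.

### Agents and chores

Each chore $j$ has a *size* $s(j)$. Costs have the form

$$c_{ij}=s(j)(1+\rho a_{ij}),$$

and we call $a_{ij}$ the *offset*. Chores are either *grains* or *lumps*. A grain has size $\gamma=\rho^5$ and a type in $V$. Agent $i$ has offset $a_{iv}$ for grains of type $v$, with one exception described below.

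There are three groups of agents.

1. **Plain agents.** For each $v\in V$ there are $D_v/\rho$ plain agents with *home type* $v$. Their offset is 0 for type $v$ and $M$ for other types.

2. **Couplers.** For each pair of distinct types, fix an order $(u,v)$. There is one coupler for each integer $\ell$ with $-2ML_{uv}<\ell\le2ML_{uv}$. Her offset is 0 for $u$. For $v$ it is $\ell/L_{uv}$, rounded down to a multiple of $\rho$. For other types it is $2M$.

3. **Keepers and workers.** Each node $g$ has $J$ keepers with home type $g$. Each keeper has $T$ *teams*. Each team has $q$ workers, one per bin of the puzzle, with home type $g'$. Keepers and workers have offset 0 for their home type and $2M$ for other types.

**Lumps.** Each team has one lump for each piece of the puzzle. Its size is $\beta/B$ times the size of the piece. Its offset is 0 for the team's keeper and for those workers of the team whose bins are allowed for the piece. Its offset is $5M$ for everyone else. A lump has size at most $\beta$, and the lumps of one keeper's teams have total size $Tq\beta=1/2$.

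**Grains.** The grains of type $v$ have total size

$$S_v=\frac{D_v}{\rho}+2M\sum_{u\neq v}L_{uv}+w_v-b_v,\qquad\text{where } w_0=0,\quad w_g=\frac J2,\quad w_{g'}=JTq. \tag{3}$$

Each worker has a *reserved set* of grains of her home type, of total size $1-\beta$. These sets are disjoint, which is possible for small $\rho$. Her offset on her own reserved grains is $-\kappa/4$ instead of 0. Everyone else treats them as ordinary grains of that type.

This completes the construction. It has polynomial size. We have $1/\rho\le n=O^*(1/\rho)$, and only $O^*(1)$ agents are not plain. The total size of all chores is $n-\sum_vb_v$.

All sizes are multiples of $\rho^5$, all offsets are multiples of $\rho$, and all costs lie in $(0,1]$. Multiplying by $\rho^{-7}$ therefore gives costs in $\{1,\dots,n^7\}$. Since $|a_{ij}|\le5M$, the ratio condition of Theorem 1 holds for small $\rho$. We analyze the unscaled costs.

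## 4. Proof of Theorem 1

Fix an EF$k$ and weakly PO allocation $X$. Let $s_i$ be the total size of $X_i$, and let $x_{iv}$ be the total size of its grains of type $v$.

**Lemma 6.** Every agent has $1-O^*(\rho)\le s_i\le1+k\beta+O^*(\rho)$. An agent without lumps has $s_i=1+O^*(\rho)$.

*Proof.* The average size is $1+O^*(\rho)$, and the least size $s_{\min}$ is at most the average. EF$k$ towards a smallest bundle gives

$$(1-5M\rho)(s_i-k\beta)\le(1+5M\rho)s_{\min}.$$

So $s_i\le s_{\min}+k\beta+O^*(\rho)$. If $i$ has no lump, we can replace $k\beta$ by $k\gamma$. Only $O^*(1)$ of the $n\ge1/\rho$ agents have lumps. Averaging over agents gives $s_{\min}\ge1-O^*(\rho)$. ∎

### 4.1 What efficiency implies

A *plan* $Y$ assigns each lump to an agent and specifies real amounts $y_{iv}\ge0$ with $\sum_iy_{iv}=S_v$. Let $s_i(Y)$ be the total size given to $i$. Define

$$A_i(Y)=\sum_{\text{lumps }j\text{ of }i}a_{ij}s(j)+\sum_va_{iv}y_{iv}-\frac\kappa4\min(y_{ig'},1-\beta),$$

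where the last term is present only if $i$ is a worker, with home type $g'$. The slopes of $A_i$ in each $y_{iv}$ lie in $[-2M,2M]$. Put $\mathrm{cost}_i(Y)=s_i(Y)+\rho A_i(Y)$.

Call a plan *integral* if all $y_{iv}$ are multiples of $\gamma$. An integral plan is realized by an allocation with exactly these costs: first give each worker as much of her reserved set as her amount permits, then distribute the other grains. The allocation $X$ defines an integral plan, also written $X$, with $\mathrm{cost}_i(X)\le c_i(X_i)$. Hence

$$\text{no integral plan }Y\text{ has }\mathrm{cost}_i(Y)<\mathrm{cost}_i(X)\text{ for all }i. \tag{4}$$

Call a plan $Y$ *proper* if $s_i(Y)=s_i$ for all $i$ and every lump is held by an agent with offset 0 for it. In a proper plan each agent has lumps of total size at most $1/2$, and hence grains of total size at least $1/3$.

The *gain* of $Y$ is $\sum_i(A_i(X)-A_i(Y))$. Its *distance* from $X$ is $d=\sum_id_i$, where $d_i$ is $\sum_v|y_{iv}-x_{iv}|$ plus the total size of the lumps that $i$ gains or loses.

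**Lemma 7 (exchange lemma).** There is a positive rational $\zeta=O^*(\rho)$, independent of $X$, with the following property. If $\tau\ge\rho^2$, every proper plan at distance at most $2r\tau$ from $X$ has gain at most $\zeta\tau$.

*Proof.* We use grains as side payments. Let $Y$ be such a plan and put $\delta_i=A_i(Y)-A_i(X)$. Then $|\delta_i|\le5Md_i$ and $d_i\le4$.

Round each $y_{iv}$ up or down to a multiple of $\gamma$, preserving the sums $S_v$. This changes each cost by at most $2r\gamma$. So agent $i$ now has cost strictly below $\mathrm{cost}_i(X)+e_i$, where $e_i=\rho\delta_i+3r\gamma$.

Put $\varepsilon=2M\rho$. Adding or removing one grain changes a cost by between $(1-\varepsilon)\gamma$ and $(1+\varepsilon)\gamma$. Each agent with $e_i>0$ puts $\lceil e_i/((1-\varepsilon)\gamma)\rceil$ grains into a pool. She has enough grains, because their total size is $O^*(\rho)$. Each other agent offers to take up to $\lfloor -e_i/((1+\varepsilon)\gamma)\rfloor$ grains.

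If the offers covered the pool, every agent would end strictly below $\mathrm{cost}_i(X)$, contradicting (4). Therefore

$$0<\sum_{e_i>0}\frac{e_i}{1-\varepsilon}+\sum_{e_i\le0}\frac{e_i}{1+\varepsilon}+n\gamma\le\sum_ie_i+2\varepsilon\sum_i|e_i|+n\gamma=\rho\sum_i\delta_i+O^*(\rho^2d+\rho^4).$$

So the gain $-\sum_i\delta_i$ is at most $O^*(\rho d+\rho^3)=O^*(\rho)\tau$. ∎

**Lemma 8.** The plan $X$ is proper. In particular, plain agents and couplers hold no lumps.

*Proof.* Suppose the lumps held at offset $5M$ have total size $\tau>0$. Then $\tau\ge\beta/B\ge\rho^2$. Move each of them to its team's keeper.

Every agent now has lumps of total size at most $1/2<s_i$. We can therefore restore all the sizes $s_i$ by moving grains of total size at most $\tau$. The resulting plan is proper and has distance at most $4\tau$. Its gain is at least $5M\tau-4M\tau>\zeta\tau$, contradicting Lemma 7. ∎

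### 4.2 Log-prices

The next lemma produces a vector $\pi$ such that $\rho\pi$ plays the role of the log-prices.

**Lemma 9.** One can compute from $X$ in polynomial time a vector $\pi\in\mathbb Q^V$ such that, for every plain agent or coupler $i$ and all types $u,v$,

$$x_{iu}\ge\rho^2\quad\Longrightarrow\quad\pi_v-\pi_u\le a_{iv}-a_{iu}+\zeta. \tag{5}$$

Moreover, $|\pi_u-\pi_v|\le M+\zeta$ for all $u,v$.

*Proof.* Form a directed multigraph on $V$. Whenever such an agent $i$ has $x_{iu}\ge\rho^2$, add an arc $u\to v$ of length $a_{iv}-a_{iu}$ for each $v\ne u$.

Given a simple cycle, let the agent of each arc $u\to v$ give up $\rho^2$ of type $u$ and receive $\rho^2$ of type $v$. This is a proper plan at distance at most $2r\rho^2$. Its gain is $-\rho^2$ times the length of the cycle. By Lemma 7, that length is at least $-\zeta$.

After adding $\zeta$ to every arc there is no negative cycle. Shortest-path distances from an added source then satisfy (5).

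For every type $u$, some plain agent has $x_{iu}\ge\rho^2$. Indeed, $S_u\ge1/\rho-O^*(1)$, the other agents hold $O^*(1)$ in total, and $n\rho^2=O^*(\rho)$. Applying (5) to this agent gives $\pi_v-\pi_u\le M+\zeta$. ∎

Call agent $i$ *$u$-pure* if $x_{iv}<\rho^2$ for every $v\ne u$.

**Lemma 10.** Let $u,v$ be distinct types, in either order.

(a) The couplers of the pair $\{u,v\}$ together hold $L_{uv}(2M+\pi_v-\pi_u)\pm3$ of type $v$. They hold $O^*(\rho^2)$ of each type outside the pair.

(b) There is a $u$-pure coupler $i=i(u,v)$ with $a_{iv}-a_{iu}\le\pi_v-\pi_u+5/C$.

(c) Every keeper and worker is pure for her home type.

*Proof.* Let $(u,v)$ be the order fixed in the construction. We prove (a) and (b) for both orders. Put $L=L_{uv}$ and $\Delta=\pi_v-\pi_u$.

A coupler of this pair has offset $2M$ for any third type. By Lemma 9 she holds less than $\rho^2$ of it. Since $1/L>\zeta+\rho$, (5) also shows that coupler $\ell$ is $v$-pure if $\ell\le L\Delta-1$, and $u$-pure if $\ell\ge L\Delta+1$.

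So at least $2ML+\lfloor L\Delta\rfloor-1$ couplers are $v$-pure, and all but at most $2ML+\lceil L\Delta\rceil$ are $u$-pure. There are $4ML$ couplers, each of size $1+O^*(\rho)$. This proves (a).

For $i(u,v)$ take the least $\ell\ge L\Delta+1$. For $i(v,u)$ take the greatest $\ell\le L\Delta-1$. Both indices are in range because $|\Delta|\le M+1$. Since $2/L+\rho\le5/C$, this proves (b).

For (c), suppose a keeper or worker with home type $u$ holds at least $\rho^2$ of another type $v$. Let her trade $\rho^2$ of it with $i(u,v)$ for the same amount of type $u$. The gain is at least $(2M-(M+1))\rho^2$, contradicting Lemma 7. ∎

Fairness now ties bundle sizes to prices. For a plain agent $i$, let $\omega_i$ be the total size of her grains outside her home type.

**Lemma 11.** After adding a computable constant to all coordinates of $\pi$, we have $\|\pi\|_\infty=O^*(1)$, and every plain agent $i$ with home type $v$ satisfies

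$$|s_i-(1-\rho\pi_v)|\le5\rho/C+O^*(\rho\omega_i+\rho^2).$$

*Proof.* Let each of $i,i'$ be a plain agent or a coupler. Suppose that all but an amount $\omega$ of $X_i$ has type $u$, and all but $\omega'$ of $X_{i'}$ has type $v$. EF$k$ gives

$$(1+\rho a_{iu})s_i\le(1+\rho a_{iv})s_{i'}+O^*(\rho\omega+\rho\omega'+\gamma).$$

Both sizes are $1+O^*(\rho)$, so

$$s_i-s_{i'}\le\rho(a_{iv}-a_{iu})+O^*(\rho\omega+\rho\omega'+\rho^2). \tag{6}$$

For each $v$, fix a $v$-pure coupler and call her size $\bar s_v$. Apply (6) with $u=v$, in both directions. Every $v$-pure coupler then has size $\bar s_v+O^*(\rho^2)$, and a plain agent with home type $v$ has size $\bar s_v+O^*(\rho\omega_i+\rho^2)$.

Applying (6) to $i=i(u,v)$ gives

$$\bar s_u-\bar s_v\le\rho(\pi_v-\pi_u+5/C)+O^*(\rho^2).$$

Shift $\pi$ so that $\bar s_0=1-\rho\pi_0$. Lemmas 6 and 9 give $\|\pi\|_\infty=O^*(1)$. The last inequality, used for $(0,v)$ and $(v,0)$, gives $|\bar s_v-(1-\rho\pi_v)|\le5\rho/C+O^*(\rho^2)$. ∎

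We use this shifted $\pi$ from now on. The shift does not affect Lemmas 9 and 10.

### 4.3 The perturbed stationarity equations

Let $w_v+f_v$ be the total amount of type $v$ held by all keepers and workers. Define the *excess* of node $g$ by

$$\Omega_g=\sum_{i\text{ a keeper or worker of }g}(s_i-1).$$

These $J+JTq$ agents hold lumps of total size exactly $J/2$. By Lemma 10(c),

$$f_0=O^*(\rho^2),\qquad f_g+f_{g'}=\Omega_g+O^*(\rho^2). \tag{7}$$

By Lemma 6, up to errors $O^*(\rho)$, we have $0\le f_g\le J(1/2+k\beta)$ and $-J/2\le f_{g'}\le JTq\,k\beta=kJ/2$. In particular, $|f_v|\le kJ$ for all $v$.

**Lemma 12.** For every type $v$, $\;|\partial_vQ(\pi)+f_v/E|\le0.03$.

*Proof.* Put $\sigma=\sum_v\pi_v$ and $W=\sum_{i\text{ plain}}\omega_i$. Define

$$\nu_v=\sum_{i\text{ plain, home}\ne v}x_{iv}\;-\sum_{i\text{ plain, home}=v}\omega_i.$$

Then $\sum_v\nu_v=0$ and $|\nu_v|\le W$.

*Step 1: market clearing.* By Lemma 11 and $5D_v/C\le10r$, the plain agents together hold

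$$D_v/\rho-D_v\pi_v+\nu_v\pm\big(10r+O^*(\rho W+\rho)\big)$$

of type $v$. Add the couplers' holdings from Lemma 10(a), and add $w_v+f_v$. The total is $S_v$. Using (2) and (3), we obtain

$$H\pi+b-C\sigma\mathbf 1+\nu+f=\chi,\qquad\|\chi\|_\infty\le13r+O^*(\rho)W. \tag{8}$$

The next three steps show that $W$ is negligible.

*Step 2: a first bound on $W$.* The product $\pi\cdot\nu$ is the sum of $x_{iv}(\pi_v-\pi_u)$ over plain agents $i$, with home type $u$, and types $v\neq u$. If $x_{iv}\ge\rho^2$, then (5) gives

$$\pi_v-\pi_u\ge M-\zeta. \tag{9}$$

The remaining amounts $x_{iv}$ sum to $O^*(\rho)$. Hence

$$\pi\cdot\nu\ge(M-1)W-1. \tag{10}$$

On the other hand, (8) and $\|\pi\|_\infty=O^*(1)$ give $\pi\cdot\nu=O^*(1+\rho W)$. For small $\rho$ it follows that $W=O^*(1)$, and so $\|\chi\|_\infty\le14r$. By the choice of $\Lambda$,

$$H\pi-C\sigma\mathbf1+\nu=\xi,\qquad\|\xi\|_\infty\le\Lambda. \tag{11}$$

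*Step 3: a bound on $\sigma$.* Average the coordinates of (11). Since $\|\pi\|_\infty\le M+1+|\sigma|$,

$$C|\sigma|\le\Lambda(M+1+|\sigma|)+\Lambda.$$

As $C=(M+3)\Lambda$, this gives $|\sigma|\le1$.

*Step 4: all plain agents are pure.* Obtain $\hat\pi$ from $\pi$ by subtracting $\sigma$ from coordinate 0. Then $\hat\pi\cdot\mathbf 1=0$ and $H\hat\pi=H\pi$. By (10), $\hat\pi\cdot\nu\ge(M-2)W-1\ge-1$. Define $\psi\ge0$ by

$$\psi^2=\hat\pi^{\mathsf T}H\hat\pi=E\sum_g\Big[\pi_g^2+K\Big(\pi_g-\pi_{g'}-\kappa\sum_{h\in I(g)}\pi_h\Big)^2\Big].$$

Then $|\pi_g|\le\psi$ and $|\pi_{g'}|\le3\psi$ for all $g$. Because $\hat\pi$ has sum zero, $\|\hat\pi\|_1\le8N\psi\le4r\psi$.

Taking the inner product of (11) with $\hat\pi$ gives $\psi^2\le4r\Lambda\psi+1$, so $\psi\le5r\Lambda$. Therefore, for all $u,v$,

$$|\pi_u-\pi_v|\le\|\hat\pi\|_1+1\le20r^2\Lambda+1<M-1.$$

So (9) never holds. Every plain agent is pure for her home type, and $W=O^*(\rho)$.

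*Step 5: conclusion.* Now (8) gives $|E\,\partial_vQ(\pi)-C\sigma+f_v|\le14r$ for all $v$. Taking $v=0$ and using (7) gives $|C\sigma|\le15r$. Hence $|E\,\partial_vQ(\pi)+f_v|\le29r\le0.03E$. ∎

Define $z_g=-\pi_g$ for $g\in G$.

**Lemma 13.** For every node $g$,

$$\pi_g-\pi_{g'}=\kappa\Big(t_g-\sum_{h\in I(g)}z_h\Big)\pm\frac\kappa4,\qquad z_g=\frac{\Omega_g}E\pm\frac14.$$

*Proof.* We have $\partial_{g'}Q=-KR_g$. Lemma 12 gives $K|R_g|\le kJ/E+0.03\le1/\beta$. Thus $|R_g|\le\kappa^2/\beta\le\kappa/4$, which is the first claim. Next,

$$\partial_gQ+\partial_{g'}Q=\pi_g-\kappa\sum_{h:\,g\in I(h)}KR_h.$$

The last term has absolute value at most $\kappa N/\beta=0.05$. Lemma 12 and (7) now give $|\pi_g+\Omega_g/E|\le0.11+O^*(\rho^2)\le 1/4$. ∎

### 4.4 The gates

Call a team *perfect* if its workers hold all of its lumps and each worker holds lumps of total size $\beta$. By Lemma 8, a perfect team displays a perfect packing of the puzzle.

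**Lemma 14.** For every node $g$:

(a) $\Omega_g\ge-O^*(\rho)$.

(b) If $\pi_g-\pi_{g'}\le-3\kappa/4$, then $\Omega_g\le E/2+O^*(\rho)$.

(c) If $\pi_g-\pi_{g'}\ge3\kappa/4$ and no team is perfect, then $\Omega_g\ge10E-O^*(\rho)$.

*Proof.* Part (a) follows from Lemma 6. For the exchanges below, note that a $u$-pure agent holds at least $1/4>\beta$ of type $u$, and recall that $5/C\le\kappa/4$.

**(b)** Suppose a worker of $g$ holds a lump, of size $\tau$. Make three transfers:

- the worker gives the lump to her keeper;
- the keeper gives $\tau$ of type $g$ to the coupler $i(g',g)$;
- the coupler gives $\tau$ of type $g'$ to the worker.

This plan is proper and has distance $6\tau\le2r\tau$. The keeper's $A_i$ is unchanged, and the worker's does not increase. By Lemma 10(b), the coupler's falls by at least $\kappa\tau/2$. This contradicts Lemma 7.

So no worker of $g$ holds a lump. Lemma 6 gives $\Omega_g\le Jk\beta+O^*(\rho)=E/2+O^*(\rho)$.

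**(c)** Suppose a keeper of $g$ holds a lump, of size $\tau$. Make the opposite transfers:

- the keeper gives the lump to a worker with offset 0 for it;
- the worker gives $\tau$ of type $g'$ to the coupler $i(g,g')$;
- the coupler gives $\tau$ of type $g$ to the keeper.

The keeper's $A_i$ is unchanged. The worker's rises by at most $\kappa\tau/4$, and the coupler's falls by at least $\kappa\tau/2$. This again contradicts Lemma 7. So every team of $g$ holds all of its lumps.

Fix such a team. Let $\lambda_i$ be the total size of worker $i$'s lumps, so that $\sum_i\lambda_i=q\beta$. Consider the plan that rearranges the team's lumps according to a perfect packing, which exists by Lemma 5, and sets

$$y_{ig'}=x_{ig'}+\lambda_i-\beta.$$

By Lemmas 6 and 10(c), $y_{ig'}\ge1-\beta-O^*(\rho)$. The plan is proper and has distance at most $4q\beta\le2$. Its gain is

$$\frac\kappa4\sum_i\big[\min(y_{ig'},1-\beta)-\min(x_{ig'},1-\beta)\big]\;\ge\;\frac\kappa4\sum_i\max(0,\,1-\beta-x_{ig'})-O^*(\rho).$$

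By Lemma 7 with $\tau=1$, the gain is at most $\zeta$. So every worker of the team has $x_{ig'}\ge1-\beta-O^*(\rho)$, and hence

$$s_i-1\ge\lambda_i-\beta-O^*(\rho).$$

The loads $\lambda_i$ are multiples of $\beta/B$ with average $\beta$. Since the team is not perfect, some worker has $\lambda_i\ge\beta+\beta/B$. Each of the $JT$ teams of $g$ contains such a worker, and all other agents have $s_i-1\ge-O^*(\rho)$. Therefore

$$\Omega_g\ge JT\beta/B-O^*(\rho)=10E-O^*(\rho).\qquad∎$$

### 4.5 Decoding

Given $X$, first check whether some team is perfect. If so, Lemma 5 yields a solution of $\mathcal I$.

Otherwise compute $\pi$ and $z$. Lemmas 13 and 14 give the following for every node $g$.

- We always have $z_g\ge-1/4-O^*(\rho)\ge-1$.
- If $\sum_{h\in I(g)}z_h\ge t_g+1$, then $\pi_g-\pi_{g'}\le-3\kappa/4$, so $z_g\le3/4+O^*(\rho)\le1$.
- If $\sum_{h\in I(g)}z_h\le t_g-1$, then $\pi_g-\pi_{g'}\ge3\kappa/4$, so $z_g\ge10-1/4-O^*(\rho)\ge8$.

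Thus $z$ satisfies (1), and Lemma 4 yields a solution of $\mathcal I$. The construction and the decoding both take polynomial time. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We follow the outline of Mahara's existence proof [14]: perturb the costs, apply a fixed-point argument to agent weights, and round on a forest. We give a finite-precision version that is a polynomial-time reduction. The notation of this section is independent of Sections 2–4.

We use the standard computational form of Sperner's lemma [16]; see also [9, Section 2]. Let $Z$ be given in binary, and let $\Gamma=\{w\in\mathbb Z_{\ge0}^n:\sum_iw_i=Z\}$. Let $\lambda:\Gamma\to[n]$ be a polynomial-time labeling with $w_{\lambda(w)}>0$ for all $w$. Then it is in PPAD to find points $w^1,\dots,w^n\in\Gamma$ with $\lambda(w^i)=i$ and pairwise $\ell_\infty$-distance at most 1.

EF1 can be checked directly and fPO by linear programming. So it suffices to reduce our problem to this one.

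**Preprocessing.** Give any chore that has zero cost for some agent to such an agent. Adding these chores to a solution of the remaining instance preserves EF1 and fPO. After scaling, we may assume $c_{ij}\in\{1,\dots,U\}$ and $m\ge1$. Put

$$\varepsilon=\frac1{10nmU^n4^{nm}},\qquad\alpha=2^{nm}\varepsilon,\qquad\delta=\frac\varepsilon{4n},\qquad Z=2Un(1+1/\delta).$$

Number the pairs $(i,j)$ by distinct integers $e(i,j)\in[nm]$, and let $\tilde c_{ij}=c_{ij}(1+\varepsilon2^{e(i,j)})$. Then $c_{ij}\le\tilde c_{ij}\le(1+\alpha)c_{ij}$. We use the following fact twice:

$$\text{if }a\ne a'\text{ are positive integers at most }U^n,\text{ then }|\log(a/a')|\ge U^{-n}. \tag{12}$$

Around any simple cycle of the complete agent–chore bipartite graph, the alternating sum of $\log\tilde c_{ij}$ has absolute value at least $\varepsilon$. To see this, consider the alternating sum of $\log c_{ij}$.

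- If it is nonzero, (12) gives the lower bound $U^{-n}-n\alpha\ge\varepsilon$.
- If it is zero, we get $2\varepsilon-n\alpha^2\ge\varepsilon$. Here we use that a signed sum of distinct numbers $2^{e(i,j)}$ is a nonzero even integer, and that $|\log(1+x)-x|\le x^2/2$ for $x\ge0$.

**The labeling.** For $w\in\Gamma$ define prices $p_j(w)=\min_iw_i\tilde c_{ij}$. Let $X(w)$ give each chore to an agent attaining this minimum. Among the agents whose bundles have least total price, let $\lambda(w)$ be one of greatest weight. Break all remaining ties by index.

If some weight is below $Z/(2Un)$, then an agent of maximum weight receives no chore, so the label has maximum weight. In every case, therefore, $w_{\lambda(w)}\ge Z/(2Un)=1+1/\delta$. In particular, the labeling is valid.

Let $w^1,\dots,w^n$ be a solution of the Sperner instance. Since $w^i_i\ge1+1/\delta$, every coordinate of every one of these points is at least $1/\delta$. So the points agree coordinatewise within a factor $1+\delta$, and so do their price vectors.

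**A forest.** Put $w=w^1$ and $p=p(w)$. Let $F$ be the bipartite graph of pairs $(i,j)$ with $w_i\tilde c_{ij}\le(1+\delta)^2p_j$. Each allocation $X(w^i)$ uses only edges of $F$. Around a cycle of $F$, the alternating sum of $\log\tilde c_{ij}$ would have absolute value at most $2n\delta<\varepsilon$. Hence $F$ is a forest.

Put

$$t=\max_i\min_hp(X_h(w^i)),\qquad t'=(1+\delta)^2t.$$

Let $P_i$ be the set of chores whose only neighbor in $F$ is $i$. Then $P_i\subseteq X_i(w^i)$. This bundle is a cheapest bundle of $X(w^i)$ at prices $p(w^i)$, because $\lambda(w^i)=i$. It follows that $p(P_i)\le t'$.

**Rounding.** Start with an allocation $X=X(w^i)$ that attains $t$, so every bundle has price at least $t$. Write $p^-(S)$ for the price of $S$ after removing its most expensive chore, with $p^-(\emptyset)=0$.

Root each tree of $F$ at an agent, and process the agents from the top down. While the current agent $i$ has $p^-(X_i)>t'$ and holds a child chore that is not a leaf, she passes that chore to one of its child agents.

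Each transfer leaves her with price above $t'\ge t$, so all bundles keep price at least $t$. When she stops, either $p^-(X_i)\le t'$, or she holds only $P_i$ and possibly her parent chore. In the second case $p^-(X_i)\le p(P_i)\le t'$ as well. Her bundle never changes again. The final allocation uses only edges of $F$ and satisfies

$$p^-(X_i)\le(1+\delta)^2p(X_h)\qquad\text{for all }i,h.$$

**The result is EF1.** Let $j$ be the most expensive chore of a nonempty bundle $X_i$. Then

$$w_ic_i(X_i\setminus\{j\})\le(1+\delta)^2p^-(X_i)\le(1+\delta)^4p(X_h)\le(1+\delta)^4(1+\alpha)\,w_ic_i(X_h).$$

The factor $(1+\delta)^4(1+\alpha)$ is less than $1+1/(mU)$. Bundle costs are integers at most $mU$, so $c_i(X_i\setminus\{j\})\le c_i(X_h)$.

**The result is fPO.** For $j\in X_i$ and any agent $h$,

$$w_ic_{ij}\le(1+\delta)^2(1+\alpha)w_hc_{hj}\le \exp(2\alpha)\,w_hc_{hj}.$$

For each $j\in X_i$ and $h\neq i$, draw an arc $i\to h$ of length $\log(c_{hj}/c_{ij})$. Every simple cycle has length at least $-2n\alpha>-U^{-n}$. By (12), its length is nonnegative.

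So there are potentials $\phi_i$ with $\exp(-\phi_i)c_{ij}\le\exp(-\phi_h)c_{hj}$ whenever $j\in X_i$. Thus $X$ minimizes a positively weighted sum of costs over all fractional allocations, and it is fPO.

All numbers used by the reduction have polynomial bit length, and every step other than solving the Sperner instance takes polynomial time. This proves Theorem 2. ∎

Corollary 3 follows, since an EF1 and fPO allocation solves each problem listed there, and every solution of those problems is EF$k$ and weakly PO.
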